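\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{question}[theo]{Question}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\title{$\Mbar_{1,n}$ is always unirational in characteristics $2$, $3$, $5$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using a tower of Artin--Schreier covers of genus zero, we give a criterion for all fibre powers of an elliptic surface to be unirational. We deduce that $\Mbar_{1,n}$ is unirational over $\Fp$ for every $n$ when $p\leq 7$, which answers a question of Sawin. For $p\geq 11$, we use the Eichler--Selberg trace formula to show that $\Mbar_{1,n}$ is not uniruled once $n>4\sqrt p$. The previous bound valid for all these primes was linear in $p$.
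\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\bigskip

This paper proves that the moduli space $\Mbar_{1,n}$ of stable $n$-pointed curves of genus one is unirational over $\Fp$ for all $n$ if $p=2,3,5$ or $7$ (Theorem \ref{main1}), and that in each characteristic $p\geq 11$ it is not uniruled for $n>4\sqrt p$ (Theorem \ref{main2}). Together these settle both the unirationality and the uniruledness of $\Mbar_{1,n}$ for large $n$ in every positive characteristic.

Over $\mathbb C$ the dividing line is at $n=11$: the space is rational for $n\leq 10$ \cite{belorousski} and has nonnegative Kodaira dimension for $n\geq 11$ \cite{binifontanari}. Unirationality for $n\leq 10$ persists in characteristic $p$, but differential forms no longer rule out a parametrization, which may be inseparable. Sawin \cite{sawin}, adapting a cohomological invariant of Ekedahl \cite{ekedahl}, showed that a $p$-ordinary cusp form of level one and weight at most $n+1$ prevents $\Mbar_{1,n}$ from being uniruled. He concluded that it is not uniruled if $p>11$ and $n\geq p-2$, or if $p=11$ and $n\geq 11$ \cite[Theorem 3.2]{sawin}.

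For $p\leq 7$ there are no such cusp forms, and Sawin asked whether $\Mbar_{1,n}$ could then be uniruled, or even unirational, for infinitely many $n$ \cite[Question 3.3]{sawin}. He noted that this would follow from a suitable higher-dimensional form of Shioda's conjecture on supersingular surfaces. That conjecture has since been disproved by Church \cite{church}, and we know of no earlier result deciding a case with $p\leq 7$ and $n\geq 11$.

We construct the parametrizations directly. The idea is easiest to see for $p=2$, where $N$ points on the curve $y^2+xy=x^3+b$ are a solution of
\[ y_i^2+x_iy_i+x_i^3=b \qquad (1\leq i\leq N). \]
Once the $x_i$ are fixed, these equations are additive in $b,y_1,\dots,y_N$, up to constants. For general $x_i$ they therefore define an affine line, however large $N$ is, although parametrizing the line requires $p$-power roots of the $x_i$. Characteristic $3$ is similar. In characteristics $5$ and $7$ the additive structure is not visible in the Weierstrass equation. We obtain it from an identity on the curve $y^2=x^{(p+1)/2}+x+b$, and use a trace to replace the irrational parameter curve of that identity by a rational one.

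Several ingredients have precedents. Fibre products of Artin--Schreier covers indexed by an $\Fp$-vector space were used by van der Geer and van der Vlugt \cite{geervlugt} to construct supersingular curves. Pries and Ulmer \cite{priesulmer} produced many points on elliptic curves by Artin--Schreier base change of the line. Zou \cite{zou} proved the unirationality of supersingular K3 surfaces of Artin invariant at most nine by making rational multisections move. Our choice of the exponent $(p+1)/2$ was suggested by the finite monodromy of the exponential sums attached to $x^{(p+1)/2}+tx$, for which see \cite{katz}.

For $p\geq 11$ we keep Sawin's obstruction and find an ordinary form of much smaller weight. When $p$ does not divide Ramanujan's $\tau(p)$, his obstruction already gives the optimal range $n\geq 11$. This covers all $11\leq p<10^{10}$ other than $2411$ and $7758337633$ \cite{lygerosrozier} and, by recent work of Wang, Yi and Zhang \cite{wyz}, a set of primes of lower density greater than $1/500$. Our bound holds for every $p\geq 11$. We do not reach the range $n\geq 11$ at the primes dividing $\tau(p)$, and we return to this at the end.

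Throughout, $\Mbar_{1,n}$ is the coarse moduli space over $\Fp$, and $n\geq 1$. Unirationality is meant over $\Fp$ and uniruledness over $\overline{\mathbb F}_p$.

\section{A Criterion for Unirationality}

In this section $p$ is any prime. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\Fp$, and an indeterminate $b$. We work inside $\Omega((b))$, on which $\Aut(\Omega)$ acts through the coefficients. Recall that $\Aut(\Omega)$ is transitive on the elements transcendental over $\Fp$, and that a perfect subfield $F\subset\Omega$ is the fixed field of $\Aut(\Omega/F)$. An \emph{additive} polynomial is one of the form $\sum_i c_it^{p^i}$.

\begin{defi}
For $s\in\Omega$ put $z_s=\sum_{i\geq 0}(sb)^{p^i}$, so that
\[ z_s-z_s^p=sb. \]
For a finite additive subgroup $W\subset\Omega$, let $L_W$ be the subfield of $\Omega((b))$ generated over $\Omega(b)$ by the $z_s$ with $s\in W$. We write $L_s$ for $L_{\Fp s}$.
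\end{defi}

The map $s\mapsto z_s$ is $\Fp$-linear and commutes with $\Aut(\Omega)$. If $s\neq0$, then $sb$ has a simple pole at infinity, so it is not of the form $g-g^p$ with $g\in\Omega(b)$. By Artin--Schreier theory, $L_W/\Omega(b)$ is therefore Galois with group $\Hom(W,\Fp)$, where $\chi$ acts by $z_s\mapsto z_s+\chi(s)$.

All these fields are rational, and they have canonical generators:

\begin{prop}\label{tower}
Let $W\subset\Omega$ be a finite additive subgroup.
\begin{enumerate}
\item[(i)] There is a unique $t_W\in b+b^2\Omega[[b]]$ such that $L_W=\Omega(t_W)$ and $b$ is an additive polynomial in $t_W$ over $\Omega$.
\item[(ii)] If $F\subset\Omega$ is a perfect subfield and $W$ is stable under $\Aut(\Omega/F)$, then
\[ L_W\cap F((b))=F(t_W). \]
\end{enumerate}
\end{prop}

\begin{proof}
We prove existence by induction on $|W|$, taking $t_W=b$ for $W=0$. Let $W=W'\oplus\Fp s$ with $s\neq 0$, and put $t=t_{W'}$. Then $sb$ is an additive polynomial in $t$. For $i\geq1$ we have
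\[ ct^{p^i}=h+(h^p-h),\qquad h=c^{1/p}t^{p^{i-1}}. \]
Applying this repeatedly, we can write $sb=rt+g-g^p$ with $r\in\Omega$ and $g\in t\Omega[t]$. The series $v=z_s-g$ has no constant term and satisfies
\[ v-v^p=rt. \]
If $r=0$, then $v\in\Fp$ and $L_W=L_{W'}$, which is impossible because the two fields have different degrees over $\Omega(b)$. So $t=(v-v^p)/r$. Hence $L_W=\Omega(t,v)=\Omega(v)$, and $b$ is an additive polynomial in $v$. Since $v=rb+O(b^2)$, we may take $t_W=v/r$.

Any generator of $L_W$ in which $b$ is a polynomial has its pole at the unique pole of $b$. Two such generators thus differ by an affine substitution, and the normalization $b+O(b^2)$ gives uniqueness.

In the situation of (ii), $\Aut(\Omega/F)$ preserves $L_W$, so it fixes $t_W$ by uniqueness. Thus $t_W\in F[[b]]$. Conversely, write an element of $L_W\cap F((b))$ as a quotient of coprime polynomials in $t_W$ with monic denominator. This expression is unique, so its coefficients are fixed by $\Aut(\Omega/F)$ and lie in $F$.
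\end{proof}

For the rest of the section, $E$ is an elliptic curve over $\Fp(b)$ with nonconstant $j$-invariant. Coordinates refer to a fixed Weierstrass equation over $\Fp(b)$. The group $\Aut(\Omega)$ fixes $\Fp(b)$, so it acts on the group $E(\Omega((b)))$.

\begin{defi}
A point of $E$ with values in an extension field of $\Fp(b)$ is \emph{moving} if it is not algebraic over $\Fp(b)$.
\end{defi}

The points that are not moving form a subgroup. A nonzero multiple of a moving point is moving, because multiplication by a nonzero integer is a finite morphism.

\begin{lem}\label{rigid}
No point of $E(\Omega(b))$ is moving.
\end{lem}

\begin{proof}
Since $j(E)\notin\Omega$, the group $E(\Omega(b))$ is finitely generated by the Lang--N\'eron theorem \cite{langneron}. It therefore equals $E(K(b))$ for some finitely generated subfield $K\subset\Omega$. Consider the set of all Laurent coefficients of the coordinates of its nonzero points. This set is contained in $K$ and is stable under $\Aut(\Omega)$. The transcendental elements of $\Omega$ form one orbit, which is not contained in $K$, so the set lies in $\overline{\mathbb F}_p$. The coordinates thus belong to $\Omega(b)\cap\overline{\mathbb F}_p((b))=\overline{\mathbb F}_p(b)$.
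\end{proof}

The next step turns a moving point parametrized by an arbitrary curve into one parametrized by a line.

\begin{prop}\label{trace}
Let $s\in\Omega$ be transcendental over $\Fp$, let $K\subset\Omega$ be a finite extension of $\Fp(s)$, and suppose that $E(L_s\cap K((b)))$ contains a moving point $P$. Then there is a transcendental $u\in\Omega$ with the following property. If $F$ is the perfect closure of $\Fp(u)$, there is a finite subgroup $W\subset\Omega$, stable under $\Aut(\Omega/F)$, such that $E(F(t_W))$ contains a moving point.
\end{prop}

\begin{proof}
Let $K'$ and $K_0$ be the perfect closures of $K$ and of $\Fp(s^{p-1})$. The extension $K'/K_0$ is finite and separable, so $K'=K_0(u)$ for some $u$. Adding $s^{p-1}$ to $u$ if necessary, we may assume that $u$ is transcendental over $\Fp$. As $K'$ has transcendence degree one, $F(s^{p-1})$ is a finite extension of $F$, and is therefore perfect. It contains $K_0$ and $u$, so
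\[ K'=F(s^{p-1}). \]

Choose $\sigma_1=1,\sigma_2,\dots,\sigma_m\in\Aut(\Omega/F)$ extending the distinct $F$-embeddings of $K'$ in $\Omega$, and put $s_i=\sigma_i(s)$. The elements $s_i^{p-1}$ are distinct, so $s_i\notin\Fp s$ for $i>1$. Let $W$ be the $\Fp$-span of the $s_i$, and let
\[ Q=\sum_{i=1}^m\sigma_i(P)\in E(L_W). \]
The group $\Aut(\Omega/F)$ permutes the embeddings of $K'$, so it preserves $W$ and fixes $Q$. By Proposition \ref{tower}(ii), $Q\in E(F(t_W))$.

To see that $Q$ is moving, let $G=\Gal(L_W/L_s)$, the group of those $\chi\in\Hom(W,\Fp)$ with $\chi(s)=0$. For $i>1$ the point $\sigma_i(P)$ is defined over $L_{s_i}$, and $G$ surjects onto $\Gal(L_{s_i}/\Omega(b))$ because $s_i\notin\Fp s$. Hence $\sum_{g\in G}g(\sigma_i(P))$ lies in $E(\Omega(b))$. It follows that
\[ \sum_{g\in G}g(Q)=|G|\,P+R \qquad\text{with } R\in E(\Omega(b)). \]
The right side is moving by Lemma \ref{rigid}. If $Q$ were algebraic over $\Fp(b)$, every $g(Q)$ would be too, since $G$ fixes $\Fp(b)$, and the left side would not be moving.
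\end{proof}

We can now show that a single moving point of the right kind suffices for every $n$.

\begin{prop}\label{criterion}
Let $K$ be a finitely generated field of transcendence degree one over $\Fp$. Let $\alpha,\beta\in K^\times$ and $\gamma\in K$, with $\alpha/\beta^p$ transcendental over $\Fp$. Regard the rational function field $K(z)$ as an extension of $\Fp(b)$ by
\begin{equation}\label{additive}
b=\alpha z^p+\beta z+\gamma.
\end{equation}
If $E(K(z))$ contains a moving point, then for each $N\geq 0$ the function field of the $\Fp(b)$-variety $E^N$ embeds in a purely transcendental extension of $\Fp$ of transcendence degree $N+1$. In particular, $\Mbar_{1,n}$ is unirational for all $n$.
\end{prop}

\begin{proof}
Embed $K$ in $\Omega$. After a finite extension, $K$ contains a root $z_0$ of the right side of \eqref{additive} and an element $s$ with $s^{p-1}=-\alpha/\beta^p$. This $s$ is transcendental over $\Fp$. The generator $v=s\beta(z-z_0)$ of $K(z)$ satisfies
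\[ v-v^p=s\bigl(\beta(z-z_0)+\alpha(z-z_0)^p\bigr)=sb. \]
So $v\mapsto z_s$ defines an embedding of $K(z)$ in $L_s\cap K((b))$ over $K(b)$. Proposition \ref{trace} now provides $u$, $F$, $W$ and a moving point $Q\in E(F(t_W))$. The coordinate $x(Q)$ is algebraic over $\Fp(b,u)$ but not over $\Fp(b)$. Hence $u$ is algebraic over $\Fp(b,x(Q))$.

Choose algebraically independent $u_1,\dots,u_N\in\Omega$ and automorphisms $\rho_i$ of $\Omega$ with $\rho_i(u)=u_i$. Put $Q_i=\rho_i(Q)$. Each $u_i$ is algebraic over $\Fp(b,x(Q_i))$, so $b,x(Q_1),\dots,x(Q_N)$ are algebraically independent over $\Fp$. Thus $(Q_1,\dots,Q_N)$ is a generic point of $E^N$. In other words, $b$ and the coordinates of the $Q_i$ generate a copy of the function field of $E^N$.

Let $F_N$ be the perfect closure of $\Fp(u_1,\dots,u_N)$, and let $V=\sum_i\rho_i(W)$. As $\rho_i(F)\subset F_N$, the finite group $V$ is stable under $\Aut(\Omega/F_N)$, and each $Q_i$ is defined over $L_V\cap F_N((b))$. By Proposition \ref{tower}(ii) this field is $F_N(t_V)$. Only finitely many elements of $F_N$ are needed to express $b$ and the coordinates of the $Q_i$ in terms of $t_V$. So for some power $q$ of $p$ they all lie in
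\[ \Fp\bigl(u_1^{1/q},\dots,u_N^{1/q},t_V\bigr), \]
which is purely transcendental over $\Fp$.

Finally, spread $E$ out over an open subset of the $b$-line and take $N=n-1$. The rational map
\[ (b,P_1,\dots,P_{n-1})\longmapsto (E_b;O,P_1,\dots,P_{n-1}) \]
from the fibre power to $\Mbar_{1,n}$ is defined over $\Fp$. It is dominant because all but finitely many $j$-invariants occur among the fibres $E_b$.
\end{proof}

\section{Application to Small Characteristics}

We verify the hypothesis of Proposition \ref{criterion} by explicit formulas. A point can be shown to be moving by looking at one leading coefficient:

\begin{lem}\label{leading}
With $b$ as in \eqref{additive}, let $f\in K(z)$ have leading term $cz^d$ at $z=\infty$. If $c^p/\alpha^d$ is transcendental over $\Fp$, then $f$ is transcendental over $\Fp(b)$.
\end{lem}

\begin{proof}
The place $z=\infty$ restricts to the place $b=\infty$ of $\Fp(b)$, whose residue field is $\Fp$. If $f$ were algebraic over $\Fp(b)$, the restriction of this place to $\Fp(b,f)$ would have finite residue field. But $f^p/b^d$ has residue $c^p/\alpha^d$.
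\end{proof}

For $p=5$ and $p=7$ we use the following identity.

\begin{lem}\label{identity}
Let $p$ be odd. Let $K=\Fp(\mu,w)$, where $\mu$ is transcendental and $w^{p-1}=2(\mu^2-1)$. In $K(t)$ put $z=t^2$ and
\begin{equation}\label{bformula}
b=\frac{z^p}{4\mu^2}+(\mu^2-1)(z-w^2).
\end{equation}
Then the two points given by
\[ x_\pm=(w\pm t)^2,\qquad y_\pm=\mu(w\pm t)\pm\frac{t^p}{2\mu} \]
are conjugate over $K(z)$ and lie on the curve $y^2=x^{(p+1)/2}+x+b$. Moreover
\begin{equation}\label{slope}
x_++x_-=2(z+w^2),\qquad
\lambda:=\frac{y_+-y_-}{x_+-x_-}=\frac{z^{(p-1)/2}+2\mu^2}{4\mu w}.
\end{equation}
\end{lem}

\begin{proof}
The substitution $t\mapsto -t$ exchanges the points and fixes $b$, so it is enough to treat the first. We have
\[ y_+^2=\mu^2(w+t)^2+(w+t)t^p+\frac{z^p}{4\mu^2},\qquad x_+^{(p+1)/2}=(w+t)(w^p+t^p). \]
Since $w^p=2(\mu^2-1)w$, this gives
\[ y_+^2-x_+^{(p+1)/2}-x_+=\frac{z^p}{4\mu^2}+(\mu^2-1)\bigl((w+t)^2-2w(w+t)\bigr)=b. \]
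The formula for $x_++x_-$ is immediate, and the one for $\lambda$ follows from $x_+-x_-=4wt$ and $y_+-y_-=2\mu t+t^p/\mu$.
\end{proof}

\begin{theo}\label{main1}
If $p\in\{2,3,5,7\}$, then $\Mbar_{1,n}$ is unirational over $\Fp$ for every $n\geq1$.
\end{theo}

\begin{proof}
In each case we give the data required by Proposition \ref{criterion}.

\emph{Characteristics $2$ and $3$.} Let $E$ be the curve $y^2+xy=x^3+b$, whose $j$-invariant is $-1/b$ in both characteristics, and let $K=\Fp(\mu)$. Take
\begin{align*}
b&=z^2+\mu z+\mu^3, & P&=(\mu,z) &&\text{if } p=2,\\
b&=-z^3+\mu z+\mu^2, & P&=(z,\mu) &&\text{if } p=3.
\end{align*}
Then $P\in E(K(z))$, and $\alpha/\beta^p=-\mu^{-p}$ is transcendental. One coordinate of $P$ equals $\mu$, so $P$ is moving by Lemma \ref{leading} with $d=0$.

\medskip
In the other two characteristics we take $K$ and $b$ from Lemma \ref{identity}. Thus $\alpha=1/(4\mu^2)$ and $\beta=\mu^2-1$, and $\alpha/\beta^p$ is transcendental. The element $\mu w^p$ is also transcendental over $\Fp$, since its $(p-1)$st power is $2\mu^{p-1}(\mu^2-1)^p$. The point $P$ will be the third point on the chord through the two conjugate points of the lemma. The chord is defined over $K(z)$, and hence so is $P$.

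\medskip
\emph{Characteristic $5$.} Let $E$ be the curve $y^2=x^3+x+b$. Its $j$-invariant $1728\cdot4/(4+27b^2)$ is nonconstant. The third point on the chord has
\[ x(P)=\lambda^2-x_+-x_-. \]
By \eqref{slope}, its leading term is $cz^4$ with $c=(4\mu w)^{-2}$. Up to a factor in $\mathbb F_5^\times$, the quotient $c^5/\alpha^4$ equals $(\mu w^5)^{-2}$. So $P$ is moving by Lemma \ref{leading}.

\medskip
\emph{Characteristic $7$.} The curve $y^2=x^4+x+b$ has genus one, and its $j$-invariant
\[ 1728\cdot\frac{256b^3}{256b^3-27} \]
is nonconstant. Setting $Y=y-x^2$ turns it into the plane cubic
\[ E:\quad Y^2+2x^2Y=x+b. \]
The projective closure is smooth, and we take the point $(0:1:0)$ as origin. The chord through the two points $(x_\pm,\,y_\pm-x_\pm^2)$ is $Y=mx+\ell$, where
\[ m=\lambda-(x_++x_-),\qquad \ell=y_+-x_+^2-mx_+. \]
By \eqref{slope}, $m$ is a polynomial in $z$ with leading term $z^3/(4\mu w)$. The element $\ell$ lies in $K(z)$ and is a polynomial of degree at most $8$ in $t$, so it is a polynomial of degree at most $4$ in $z$. Substituting the chord into the equation of $E$ gives
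\[ 2mx^3+(m^2+2\ell)x^2+(2m\ell-1)x+\ell^2-b=0. \]
Two of the roots are $x_+$ and $x_-$, so the third is
\[ x(P)=-\frac m2-\frac{\ell}{m}-2(z+w^2). \]
The last two terms have degree at most one in $z$. The leading term of $x(P)$ is therefore $cz^3$ with $c=-1/(8\mu w)$. Up to a factor in $\mathbb F_7^\times$, the quotient $c^7/\alpha^3$ equals $(\mu w^7)^{-1}$. So $P$ is moving by Lemma \ref{leading}.
\end{proof}

\begin{remark}
Lemma \ref{identity} holds for every odd prime, but its curve has genus $\lfloor (p-1)/4\rfloor$, which equals one only for $p=5$ and $p=7$. No other choice of curve can work for larger $p$. Indeed, by Sawin's theorem the conclusion of Proposition \ref{criterion} is false for $p\geq11$, so its hypothesis fails for every $E$ with nonconstant $j$-invariant.
\end{remark}

\section{Calculations with the Trace Formula}

Write $S_k$ for the space of cusp forms of level one and weight $k$. An eigenform in $S_k$ is \emph{$p$-ordinary} if its $T_p$-eigenvalue is a unit at some prime above $p$. The geometric input for this section is the following result.

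\begin{theo}[{Sawin \cite[Theorem 2.3]{sawin}}]\label{obstruction}
Suppose that some eigenform in $S_k$ is $p$-ordinary. Then $\Mbar_{1,n}$ is not uniruled in characteristic $p$ for any $n\geq k-1$.
\end{theo}

The hypothesis holds whenever the integer $\Tr(T_p\mid S_k)$ is not divisible by $p$. As in Birch's work \cite{birch}, we view these traces as moments of a distribution on the Hasse interval $|a|<2\sqrt p$. The interval is short, so not many consecutive moments can vanish modulo $p$.

For a positive integer $D\equiv0,3\pmod4$, let $H(D)$ be the Hurwitz class number. It counts the $SL_2(\mathbb Z)$-classes of positive definite integral binary quadratic forms of discriminant $-D$, where multiples of $x^2+y^2$ and of $x^2+xy+y^2$ have weights $1/2$ and $1/3$. In particular, $6H(D)$ is a positive integer. For even $k\geq4$ the Eichler--Selberg trace formula \cite{zagier} reads
\begin{equation}\label{ES}
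\Tr(T_p\mid S_k)=-1-\frac12\sum_{\substack{a\in\mathbb Z\\ a^2<4p}}P_k(a,p)\,H(4p-a^2),
\end{equation}
where $P_k(a,p)$ is the coefficient of $X^{k-2}$ in $(1-aX+pX^2)^{-1}$. Its counterpart in weight two is the Kronecker--Hurwitz relation
\begin{equation}\label{KH}
\sum_{\substack{a\in\mathbb Z\\ a^2<4p}}H(4p-a^2)=2p.
\end{equation}

\begin{prop}\label{ordinary}
For every prime $p\geq11$ there is a $p$-ordinary eigenform in $S_k$ for some $k\leq2\lfloor2\sqrt p\rfloor+2$.
\end{prop}

\begin{proof}
Put $A=\lfloor2\sqrt p\rfloor$. For $p=11$ and $p=13$ we have $2A+2\geq12$, and Ramanujan's form $\Delta\in S_{12}$ is $p$-ordinary, as
\[ \tau(11)=534612\equiv1\pmod{11},\qquad \tau(13)=-577738\equiv8\pmod{13}. \]

Let $p\geq17$, so that $A\geq8$ and $2A<p$. Define $p$-integral rational numbers
\[ h_1=H(4p-1)+1,\qquad h_a=H(4p-a^2)\quad(2\leq a\leq A). \]
We have $P_k(a,p)\equiv a^{k-2}\pmod p$. Pairing $a$ with $-a$ in \eqref{ES}, we obtain
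\[ -\Tr(T_p\mid S_{2m+2})\equiv\sum_{a=1}^{A}h_a\,a^{2m}\pmod p\qquad(m\geq1). \]
Suppose that these traces are divisible by $p$ for all $1\leq m\leq A$. Since $2A<p$, the squares $1^2,\dots,A^2$ are distinct and nonzero modulo $p$. The Vandermonde matrix $(a^{2m})_{1\leq a,m\leq A}$ is therefore invertible modulo $p$, and every $h_a$ is congruent to zero. For $2\leq a\leq A$ the positive integer $6H(4p-a^2)$ is then at least $p$. Hence
\[ \sum_{a^2<4p}H(4p-a^2)\geq 2(A-1)\frac p6\geq\frac{7p}{3}, \]
contradicting \eqref{KH}. So $\Tr(T_p\mid S_k)$ is prime to $p$ for some even $k$ with $4\leq k\leq2A+2$.
\end{proof}

\begin{theo}\label{main2}
Let $p\geq11$. Then $\Mbar_{1,n}$ is not uniruled in characteristic $p$ for $n\geq2\lfloor2\sqrt p\rfloor+1$, and in particular for $n>4\sqrt p$.
\end{theo}

\begin{proof}
Apply Theorem \ref{obstruction} to the eigenform given by Proposition \ref{ordinary}.
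\end{proof}

Theorem \ref{main1} shows that, for large $n$, ordinary cusp forms are the only obstruction:

\begin{cor}\label{dichotomy}
For a prime $p$, the following are equivalent.
\begin{enumerate}
\item[(i)] $p\leq7$.
\item[(ii)] $\Mbar_{1,n}$ is unirational over $\Fp$ for every $n$.
\item[(iii)] $\Mbar_{1,n}$ is uniruled in characteristic $p$ for infinitely many $n$.
\item[(iv)] No cuspidal eigenform of level one is $p$-ordinary.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{main1} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. Theorem \ref{obstruction} gives (iii)$\Rightarrow$(iv), and Proposition \ref{ordinary} gives (iv)$\Rightarrow$(i).
\end{proof}

The equivalence of (i) and (iv) was known from congruences between modular forms. The route from (i) to (iv) through (ii) supplies the geometric explanation sought in \cite[\S3]{sawin}.

\medskip
We close with the statement that would complete the classification.

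\begin{question}
Is $\Mbar_{1,n}$ non-uniruled for all $n\geq11$ in every characteristic $p\geq11$?
\end{question}

By Theorems \ref{obstruction} and \ref{main2}, a counterexample must satisfy $p\mid\tau(p)$ and $11\leq n<4\sqrt p$. The first such pair is $(p,n)=(2411,11)$, which we cannot decide. Theorem \ref{obstruction} does not apply to it, since $\Delta$ is the only normalized cuspidal eigenform of level one and weight at most $12$. A positive answer would therefore need a different obstruction. We also do not know whether there is a single $n$ for which $\Mbar_{1,n}$ is non-uniruled in all characteristics $p\geq11$.

\end{document}
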